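\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\Leb}{\operatorname{Leb}}

\title{Spectral disjointness of all rescalings of typical surface flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider three classes of flows:
\begin{enumerate}
\item special flows over an arbitrary irrational rotation, under a roof with one symmetric logarithmic singularity or one jump;
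\item special flows over almost every interval exchange transformation (IET), under any roof with symmetric logarithmic singularities or with non-zero mean slope;
\item the vertical flow on almost every translation surface of genus at least two.
\end{enumerate}
For each such flow we prove that $\{T_{Kt}\}_{t\in\R}$ and $\{T_{Lt}\}_{t\in\R}$ are spectrally disjoint for all non-zero real $K,L$ with $|K|\ne|L|$. The second class contains the typical minimal locally Hamiltonian flow with simple saddles in every genus. We also prove that the positive powers of almost every IET which is not a rotation are pairwise spectrally disjoint.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \emph{rescaling} of a measure preserving flow $\{T_t\}_{t\in\R}$ is a flow $\{T_{Kt}\}_{t\in\R}$ with $K\neq0$. The \emph{self-similarity} problem asks whether two different rescalings can be isomorphic, see \cite{FL09,Ku}. A negative answer can be strengthened in two steps: the rescalings may be disjoint in the sense of Furstenberg, or even spectrally disjoint. Danilenko and Ryzhikov \cite{DR} proved disjointness of rescalings for a generic flow. Disjointness of rational rescalings is also a standard route to M\"obius orthogonality \cite{BSZ}. Our starting point is the paper of Berk and Kanigowski \cite{BK}, who proved spectral disjointness of \emph{rational} rescalings for several special flows related to surfaces.

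There are two evident restrictions. The rescalings by $K$ and $-K$ have the same spectral type, and a non-zero eigenvalue produces common eigenvalues of rational rescalings. The following definition takes both into account. Here $\sigma^c$ is the continuous part of the maximal spectral type.

\begin{definition}
A flow has \emph{separated rescalings} if, for all $s\in\R\setminus\{0,1,-1\}$ and $c\in\R$, the measure $\sigma^c$ is singular to its image under $\theta\mapsto s\theta+c$.
\end{definition}

If such a flow is weakly mixing, then $\{T_{Kt}\}_{t\in\R}$ and $\{T_{Lt}\}_{t\in\R}$ are spectrally disjoint for \emph{all} non-zero real $K,L$ with $|K|\neq|L|$. Since translations are allowed, the automorphisms $T_K$ and $T_L$ are spectrally disjoint as well. Our first result concerns rotations.

\begin{theorem}\label{thm:rot}
Let $f(x)=-C_f\log x-C_f\log(1-x)+g(x)$, where $C_f\ge0$, $g$ is absolutely continuous on $[0,1]$ and $\inf f>0$. Assume that $C_f>0$ or $g(0)\ne g(1)$. Then for every irrational $\alpha$ the special flow under $f$ over the rotation by $\alpha$ is weakly mixing and has separated rescalings.
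\end{theorem}

Theorem 1.1 of \cite{BK} treats almost every $\alpha$, rational $K/L$, $C_f>0$ and $g\in C^3(\T)$.

Now let $T=T_{\pi,\la}$ be an IET of $[0,1)$ with intervals $I_a=[l_a,r_a)$, $a\in\cA$. We consider roofs with $\inf f>0$ of the form
\begin{equation}\label{eq:roof}
f=f_0+g,\qquad f_0(x)=-C_a^+\log(x-l_a)-C_a^-\log(r_a-x)\quad\text{on }I_a,
\end{equation}
where $C_a^\pm\geq0$, $\sum_aC_a^+=\sum_aC_a^-=:C_f$, and $g$ is absolutely continuous on each $I_a$ with $g'\in L^1$.

\begin{theorem}\label{thm:iet}
For every irreducible $\pi$ and almost every $\la$ the following holds.
\begin{enumerate}
\item[(i)] For every roof \eqref{eq:roof} with $C_f>0$ or $\int g'\ne0$, the special flow over $T_{\pi,\la}$ is weakly mixing and has separated rescalings.
\item[(ii)] For almost every $\beta\in[0,1)$ and every positive $f=g+b\mathbf 1_{[\beta,1)}$, with $b\neq0$ and $g$ constant on each $I_a$, the special flow over $T_{\pi,\la}$ has separated rescalings.
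\end{enumerate}
\end{theorem}

Theorem 1.2 of \cite{BK} concerns rational rescalings, for piecewise linear roofs and for the roofs in (ii). In (ii) weak mixing can fail, for instance when $f$ is integer valued, so the statement has to refer to $\sigma^c$. By the special flow representation of locally Hamiltonian flows (see \cite[Lemma 2.4]{BU} and \cite{FKU}), part (i) has the following consequence. The word typical refers to the Katok fundamental class.

\begin{corollary}
Let $\{\varphi_t\}_{t\in\R}$ be a typical minimal locally Hamiltonian flow with only simple saddles on a surface of genus at least two. Then $\{\varphi_{Kt}\}_{t\in\R}$ and $\{\varphi_{Lt}\}_{t\in\R}$ are spectrally disjoint for all non-zero real $K,L$ with $|K|\ne|L|$.
\end{corollary}

The closest earlier result is due to Berk and Ulcigrai \cite{BU}. They proved Furstenberg disjointness of the rational rescalings of these flows, and asked whether spectral disjointness holds, at least in genus two. Fr\k{a}czek, Kanigowski and Ulcigrai \cite{FKU} proved that these flows have singular spectrum and that a typical pair of them is spectrally disjoint. Asymmetric singularities, studied in \cite{KLU}, are not covered by our method.

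Our last result dispenses with the additional discontinuity $\beta$.

\begin{theorem}\label{thm:transl}
\begin{enumerate}
\item[(i)] In every stratum of translation surfaces of genus at least two, the vertical flow of Masur--Veech almost every surface is weakly mixing and has separated rescalings.
\item[(ii)] Let $\pi$ be irreducible and not a rotation. For almost every $\la$, the powers $T_{\pi,\la}^K$ and $T_{\pi,\la}^L$ are spectrally disjoint for all non-zero integers $K,L$ with $|K|\ne|L|$.
\end{enumerate}
\end{theorem}

Weak mixing here is the theorem of Avila and Forni \cite{AF}. Part (ii) is false for rotations. Earlier results on powers concern IETs of three intervals \cite{CE} and degenerate permutations \cite{BK}.

As in \cite{BK}, we compare weak limits of Koopman operators. We find times $a_n$ with a non-trivial limit, and show that the times $sa_n$ are mixing, or partially mixing, for all $0<s<1$ at once. The reason is that an orbit of length $a_n$ drifts exactly once across a cylinder with a much shorter period. At time $sa_n$ it has reached a place where this period is different, and commutation of the flow with itself turns the difference into mixing (Proposition \ref{prop:crit}). Rotations of bounded type have no such cylinders, and there we use many scales simultaneously. For translation flows we let the orbit cross two cylinders. A failure of disjointness then forces a part of the spectrum to have dimension zero, which is excluded by \cite{AFS,BS,Fo}.

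Several ingredients come from earlier work. Integral operators as weak limits, the use of their exponential tails, and the iteration of a dilation in Section \ref{sec:rot} go back to Fr\k{a}czek and Lema\'nczyk \cite{FL03,FL05,FL09}. The cancellations in Birkhoff sums of $f'$ over IETs were discovered by Ulcigrai \cite{Ul}. They were combined with rigidity in \cite{FKU}, where mixing times are also obtained from multiples of rigidity times, by shearing. We prove the uniform version of these estimates that we need. Induction times at which an IET resembles a rotation are used in \cite{BK,BU}.

\medskip
\textbf{Outline of the paper:} Section \ref{sec:def} fixes notation, and Section \ref{sec:crit} contains the criterion. Theorems \ref{thm:rot}, \ref{thm:iet} and \ref{thm:transl} are proved in Sections \ref{sec:rot}, \ref{sec:iet} and \ref{sec:const} respectively.

\section{Basic definitions}\label{sec:def}

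\subsection{Spectral theory}
For a flow $\{T_t\}_{t\in\R}$ on a standard probability space, put $U_tF=F\circ T_t$. The spectral measure of $F\in L^2$ is defined by $\langle U_tF,F\rangle=\int e^{i\theta t}\,d\sigma_F(\theta)$. Let $\sigma$ be the maximal spectral type. The measures $\sigma_F$ are exactly the finite measures absolutely continuous with respect to $\sigma$. Two systems are \emph{spectrally disjoint} if their maximal spectral types on functions of zero mean are mutually singular.

We write $U_{t_n}\to\Psi$ if $e^{i\theta t_n}\to\Psi(\theta)$ in the weak-$*$ topology of $L^\infty(\sigma)$. Equivalently, $U_{t_n}$ converges weakly to the operator $\Psi(U)$ given by the spectral theorem. Every sequence of times has a subsequence along which such a limit exists.

A probability measure $P$ on $\R$ has \emph{exponential decay} if $\int e^{\ep|r|}dP(r)<\infty$ for some $\ep>0$. Then $\hat P(\theta)=\int e^{i\theta r}dP(r)$ is real analytic, so it has at most countably many zeros.

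An \emph{obstruction} is a triple $(\rho,s,c)$, where $0<s<1$, $c\in\R$, and $\rho$ is a non-atomic probability measure such that both $\rho$ and its image under $\theta\mapsto s\theta+c$ are absolutely continuous with respect to $\sigma$. The type of $\sigma$ is symmetric and affine maps can be inverted. Hence a flow has separated rescalings if and only if it has no obstruction.

\begin{lemma}\label{lem:obs}
Let $(\rho,s,c)$ be an obstruction. If $U_{a_n}\to\Phi$ and $U_{sa_n}\to\Psi$, then there is $\zeta$ with $|\zeta|=1$ such that $\Psi(\theta)=\zeta\Phi(s\theta+c)$ for $\rho$-a.e.\ $\theta$.
\end{lemma}
\begin{proof}
We have $e^{i(s\theta+c)a_n}\to\Phi(s\theta+c)$ and $e^{is\theta a_n}\to\Psi(\theta)$ in the weak-$*$ topology of $L^\infty(\rho)$. Take for $\zeta$ a limit point of $e^{-ica_n}$.
\end{proof}

\subsection{Rotations and IETs}\label{sec:iets}
\subsubsection*{Irrational rotations}
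Let $\T=\R/\Z$ and let $\|x\|$ be the distance from $x$ to $\Z$. Let $\mathfrak a_m$ be the partial quotients of $\alpha$ and $p_m/q_m$ its convergents, with $q_{-1}=0$ and $q_0=1$. Put $\delta_m=q_m\alpha-p_m$. Then
\[
\frac1{q_{m+1}+q_m}<|\delta_m|<\frac1{q_{m+1}},\qquad \|j\alpha\|\ge|\delta_{m-1}|>\frac1{2q_m}\quad(0<j<q_m).
\]
For $0\le j<q_m$ the point $j\alpha$ is within $1/q_m$ of $jp_m/q_m$.

\subsubsection*{Interval exchange transformations}
We refer to \cite{Vi} for Rauzy--Veech induction. Fix an irreducible permutation $\pi$ of an alphabet $\cA$ with $d\geq2$ letters, and let $\Lambda$ be the open simplex of length vectors. Almost every $T_{\pi,\la}$ is ergodic \cite{Ma,Ve82}. The \emph{genus} of $\pi$ is half the rank of its intersection form $\Omega_\pi$.

By \cite{Ra}, the Rauzy class of $\pi$ contains a permutation $\hat\pi$ whose top row begins with a letter $\sA$ and ends with a letter $\sB$, and whose bottom row begins with $\sB$ and ends with $\sA$. We call the remaining letters \emph{middle} letters. Fix a Rauzy path $\gamma$ which ends at $\hat\pi$ and has a positive matrix. For almost every $\la$ it occurs infinitely often in the Rauzy path of $(\pi,\la)$. Keep every $|\gamma|$-th occurrence, so that the retained ones do not overlap. The end of the $i$-th retained occurrence will be called \emph{level $i$}.

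At level $i$ we have an induced IET with permutation $\hat\pi$, domain $I^i$, and intervals $I^i_a$ of lengths $\la_a^i$ and return times $q_a^i$. The \emph{floors} $T^nI_a^i$, $0\le n<q^i_a$, partition $[0,1)$, and each of them lies in one exchanged interval of $T$. There are positive integer matrices $M_i$ with $\la^i=M_i\la^{i+1}$ and $q^{i+1}=M_i^{\top}q^i$. For a roof equal to $h_a>0$ on $I_a$, let $h_a^i$ be its sum along the tower over $I_a^i$, so that $h^{i+1}=M_i^\top h^i$. Put $Q_i=\max_aq_a^i$, and let $\|M\|$ denote the largest column sum of $M$. We use three standard facts.

\smallskip
(F1) There is $\nu$, depending only on $\gamma$, such that $q^i_a\le\nu q^i_b$ and $h^i_a\le\nu h^i_b$ for all $a,b$. Hence $1/Q_i\le|I^i|\le\nu/Q_i$. The numbers $\min_aq_a^i$ and $\min_ah_a^i$ at least double from one level to the next.

\smallskip
(F2) There is $\xi\in(0,1)$ with the following property. If $j<l$, $F$ is a floor of level $j$, and the orbit segment $\cO$ is one full passage through a tower of level $l$, then
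\[
\#(\cO\cap F)=\#\cO\,|F|\,\bigl(1+O(\xi^{l-j})\bigr).
\]
Indeed, the left side is an entry of $M_j\cdots M_{l-1}$. The matrix of $\gamma$ contracts the Hilbert metric, so the columns of this product are $O(\xi^{l-j})$ apart in that metric. After division of the $b$-th column by $q_b^l$, all columns have scalar product one with $q^j$, and $\la^j$ is a convex combination of them.

\smallskip
(F3) For almost every $\la$,
\[
\limsup_{n\to\infty}\frac1n\sum_{i\le n}\log\|M_i\|<\infty,\qquad
\lim_{K\to\infty}\limsup_{n\to\infty}\frac1n\sum_{i\le n,\ \|M_i\|>K}\log\|M_i\|=0 .
\]
This is the ergodic theorem for the first return of the normalized induction to the simplex of $\gamma$. That map has an ergodic invariant probability equivalent to Lebesgue measure, and its cocycle is log-integrable \cite{Ve82,Zo}.

\smallskip
Let $\mathcal F_i$ be the $\sigma$-algebra on $\Lambda$ generated by the Rauzy path up to level $i$. The next lemma lets us prescribe the future after any recurrent condition on the past.

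\begin{lemma}\label{lem:future}
Let $E_i\in\mathcal F_i$ and let $O\subset\Lambda$ be open and non-empty. For almost every $\la$ which belongs to infinitely many $E_i$, there are infinitely many $i$ with $\la\in E_i$ and $\la^i/|I^i|\in O$.
\end{lemma}
\begin{proof}
Given $\mathcal F_i$, the vector $x=\la^i/|I^i|$ has density on $\Lambda$ proportional to $(\sum_aq^i_ax_a)^{-d}$. By (F1) it lies in $O$ with conditional probability at least some $c_O>0$. Let $D_n=\bigcup_{i\ge n}(E_i\cap\{\la^i/|I^i|\in O\})$. For $i\ge n$ we get $\Leb(D_n\mid\mathcal F_i)\ge c_O\mathbf 1_{E_i}$. The $\mathcal F_i$ generate the Borel sets modulo null sets, so the left side tends to $\mathbf 1_{D_n}$ almost surely. Hence almost every point of $\limsup E_i$ lies in every $D_n$.
\end{proof}

\subsection{Special flows}
Let $T$ be an ergodic automorphism of $(X,\mu)$ and let $f\in L^1$ satisfy $\inf f>0$. Write $S_nf$, $n\in\Z$, for the Birkhoff cocycle. The special flow acts on $X^f=\{(x,r):0\le r<f(x)\}$ by
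\[
T^f_t(x,r)=(T^Nx,\,r+t-S_Nf(x)),
\]
where $N=N((x,r),t)$ is determined by $S_Nf(x)\le r+t<S_{N+1}f(x)$. It is ergodic for the normalized product measure $\mu^f$, and $N(z,t)/t\to1/\int f$ almost everywhere. Functions on $X$ are also regarded as functions on $X^f$. For them, tightness and convergence in measure have the same meaning for $\mu$ and for $\mu^f$. In relations between functions, $o(1)$ means convergence to zero in measure.

\section{Criterion on spectral disjointness}\label{sec:crit}

A sequence $V_n:X^f\to\R^k$ is \emph{asymptotically invariant} if $V_n\circ T^f_t-V_n=o(1)$ for each $t$. For functions on $X$ this follows from $V_n\circ T-V_n=o(1)$.

\begin{lemma}\label{lem:avg}
Let $V_n$ be asymptotically invariant and converge in law to $V$. Let $\Gamma:\R^k\times X^f\to\mathbb C$ be bounded, measurable and uniformly Lipschitz in the first variable. Then
\[
\int\Gamma(V_n(z),z)\,d\mu^f(z)\to\E\int\Gamma(V,z)\,d\mu^f(z).
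\]
\end{lemma}
\begin{proof}
If $\chi$ is bounded and Lipschitz, every weak limit point of $\chi(V_n)$ in $L^2$ is invariant. So $\chi(V_n)$ converges weakly to the constant $\E\chi(V)$. By a partition of unity, $\Gamma$ is approximated by finite sums $\sum_j\chi_j(v)\Gamma(v_j,z)$, uniformly for $v$ in a compact set. Tightness completes the proof.
\end{proof}

Taking $\Gamma=\chi(v)/f(x)$, we see that for asymptotically invariant functions on $X$ the limit laws under $\mu$ and $\mu^f$ coincide.

\begin{definition}
A sequence $(q_n,a_n)\in\Z\times\R$ is \emph{tight} if $\mu(T^{q_n}A\triangle A)\to0$ for all measurable $A$, and the laws of the functions $Y_n=a_n-S_{q_n}f$ form a tight family. We call $Y_n$ the \emph{lag} of the sequence.
\end{definition}

The lag is asymptotically invariant, because $Y_n\circ T-Y_n=f-f\circ T^{q_n}$. Part (i) of the next proposition is essentially in \cite{FL05}. Part (ii) is our main tool.

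\begin{proposition}\label{prop:crit}
\begin{enumerate}
\item[(i)] If $(q_n,a_n)$ is tight and its lag converges in law to $P$, then $U_{a_n}\to\hat P$. If $P$ is non-atomic, the flow is weakly mixing.
\item[(ii)] Let $Y_n^1,\dots,Y_n^k$ be the lags of $k$ tight sequences, and let $t_n$ be any times with $U_{t_n}\to\Psi$. Put $D^j_n=Y^j_n\circ T^f_{t_n}-Y^j_n$, and suppose that $(D_n^1,\dots,D_n^k)$ converges in law to $(D^1,\dots,D^k)$. Then
\[
|\Psi(\theta)|^2\le\E\Bigl|\frac1k\sum_{j=1}^ke^{i\theta D^j}\Bigr|^2\qquad\text{for $\sigma$-a.e. }\theta.
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\mathcal S$ be the set of bounded Borel functions on $X^f$ which are uniformly Lipschitz along orbits. Smoothing along the flow shows that $\mathcal S$ is dense in $L^2$. For a tight sequence and $F\in\mathcal S$ we claim that
\begin{equation}\label{eq:lag}
F(T^f_{a_n}z)=F(T^f_{Y_n(z)}z)+o(1).
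\end{equation}
Indeed, $T^f_{a_n}(x,r)=T^f_{r+Y_n(x)}(T^{q_n}x,0)$. By rigidity, $F(T^f_t(T^{q_n}x,0))-F(T^f_t(x,0))=o(1)$ for each $t$. By the Lipschitz property, the same holds for the supremum over $t$ in a bounded interval. Since $r+Y_n(x)$ is tight, \eqref{eq:lag} follows.

By \eqref{eq:lag} and Lemma \ref{lem:avg}, $\langle U_{a_n}F,F\rangle\to\int\langle U_rF,F\rangle\,dP(r)$, which means that $U_{a_n}\to\hat P$. At an eigenvalue $\theta$ this gives $|\hat P(\theta)|=1$. If $P$ is non-atomic, this forces $\theta=0$. So (i) holds.

For (ii), consider first one of the tight sequences and drop its index. Let $F,G\in\mathcal S$ and $Y_n'=Y_n\circ T^f_{t_n}$. The map $T^f_{a_n}$ preserves $\mu^f$ and commutes with $T^f_{t_n}$. Hence \eqref{eq:lag} gives
\[
\langle U_{t_n}F,G\rangle=\int F\bigl(T^f_{t_n+Y_n'(z)}z\bigr)\,\overline{G\bigl(T^f_{Y_n(z)}z\bigr)}\,d\mu^f+o(1).
\]
Given $\ep>0$, choose finitely many Lipschitz functions $\chi_l\ge0$, supported in intervals $[r_l-\ep,r_l+\ep]$, with $\sum_l\chi_l\le1$ and $\int\sum_l\chi_l(Y'_n)\,d\mu^f\ge1-\ep$ for all $n$. Up to $O(\ep)$ the last integral equals
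\[
\sum_l\int\chi_l(Y'_n(z))\,F\bigl(T^f_{t_n+r_l}z\bigr)\,\overline{G\bigl(T^f_{Y_n(z)}z\bigr)}\,d\mu^f .
\]
In the $l$-th term replace $z$ by $T^f_{-r_l}z$. Both $Y_n$ and $Y_n'$ are asymptotically invariant, so this term becomes
\[
\int\chi_l(Y'_n(z))\,F\bigl(T^f_{t_n}z\bigr)\,\overline{G\bigl(T^f_{Y_n(z)-r_l}z\bigr)}\,d\mu^f+o(1).
\]
Summing over $l$ and letting $\ep\to0$, we obtain
\[
\langle U_{t_n}F,G\rangle=\int F\bigl(T^f_{t_n}z\bigr)\,\overline{G\bigl(T^f_{-D_n(z)}z\bigr)}\,d\mu^f+o(1).
\]
Now average this identity over the $k$ sequences. The Cauchy--Schwarz inequality and Lemma \ref{lem:avg} give
\[
|\langle\Psi(U)F,G\rangle|^2\le\|F\|^2\,\E\Bigl\|\frac1k\sum_jU_{-D^j}G\Bigr\|^2
=\|F\|^2\int\E\Bigl|\frac1k\sum_je^{i\theta D^j}\Bigr|^2d\sigma_G(\theta).
\]
Taking the supremum over $F$, we see that $\int|\Psi|^2d\sigma_G$ is at most the last integral. This holds for all $G\in\mathcal S$, hence for all $G\in L^2$, and (ii) follows.
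\end{proof}

In applications of the next statement, $v_n$ is the transverse coordinate in a cylinder of period $p_n$, and $q_n$ is the time needed to cross this cylinder.

\begin{corollary}\label{cor:crit}
Let $(p_n,b_n)$ and $(q_n,a_n)$ be tight, with $p_n,q_n>0$ and $p_n/q_n\to0$, and let $a_n-S_{q_n}f$ converge in law to $P$. Let $v_n:X\to\T$ converge in law to Lebesgue measure, and let $Y:\T\to\R$ be continuous almost everywhere. Suppose that
\begin{gather}
b_n-S_{p_n}f=Y(v_n)+o(1),\label{eq:c1}\\
\max_{0\le N\le q_n}\bigl\|v_n\circ T^N-v_n-N/q_n\bigr\|=o(1).\label{eq:c2}
\end{gather}
Then the flow has separated rescalings in each of the following cases:
\begin{enumerate}
\item[(a)] $P$ has exponential decay, and on $(0,1)$ the function $Y$ is strictly concave, or affine and non-constant;
\item[(b)] $P$ is a Dirac mass, and on $(0,1)$ the function $Y$ is a step function with exactly one jump.
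\end{enumerate}
\end{corollary}
\begin{proof}
Suppose that $(\rho,s,c)$ is an obstruction, and pass to a subsequence with $U_{sa_n}\to\Psi$. By \eqref{eq:c1}, \eqref{eq:c2} and the cocycle identity, for each $j\geq1$ the sequence $(jp_n,jb_n)$ is tight, with lag $jY(v_n)+o(1)$. Tightness and the ergodic theorem give $a_n/q_n\to\int f$. Hence $N(z,sa_n)/q_n=s+o(1)$, and \eqref{eq:c2} yields $v_n\circ T^f_{sa_n}=v_n+s+o(1)$.

So Proposition \ref{prop:crit}(ii) applies with $D^j=jD$, where $D=Y(V+s)-Y(V)$ and $V$ is uniform on $\T$. Letting $k\to\infty$ we get $|\Psi(\theta)|^2\le\mathbb P(\theta D\in2\pi\Z)$. The law of $D$ has at most countably many atoms. Therefore the right side equals $\mathbb P(D=0)$ for all but countably many $\theta$. By Lemma \ref{lem:obs},
\[
|\hat P(s\theta+c)|^2\le\mathbb P(D=0)\qquad\text{for $\rho$-a.e. }\theta.
\]
In case (a), $Y(v+s)-Y(v)$ has at most one zero in each of $(0,1-s)$ and $(1-s,1)$. So the right side is zero, whereas $\hat P$ has at most countably many zeros. In case (b) the left side is one and the right side is less than one. Both cases are contradictory.
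\end{proof}

\section{Flows over rotations and logarithmic singularity}\label{sec:rot}

In this section $Tx=x+\alpha$ and $f$ is as in Theorem \ref{thm:rot}. Multiplying $f$ by a constant only rescales the flow, so we assume that $\int f=1$. Let $\psi(x)=\{x\}-\frac12$ and $\kappa=g(1)-g(0)$. Then $f=1+\phi+g_0$, where $g_0$ is absolutely continuous on $\T$ with zero mean, and
\[
\phi(x)=\kappa\psi(x)-C_f\log|2\sin\pi x|=\kappa\psi(x)+\pi C_f\tilde\psi(x).
\]
Here $\tilde\psi$ is the conjugate function of $\psi$. Note that $\hat\phi(k)=\hat\phi(1)/k\ne0$ for $k\geq1$. The sums $S_{q_m}g_0$ tend to zero uniformly, by the Denjoy--Koksma inequality and approximation of $g_0$ in variation by trigonometric polynomials. We put $Z_m=S_{q_m}\phi$.

\subsection{Estimates on Birkhoff sums}
\begin{lemma}\label{lem:rotest}
There are $C,\ep>0$ such that for every irrational $\alpha$:
\begin{enumerate}
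\item[(a)] $\int e^{\ep|Z_m|}\le C$;
\item[(b)] $\|Z_m(\cdot+y)-Z_m\|_2^2\le Cq_m|y|$ for $|y|\le\frac1{2q_m}$, and $\|Z_m\circ T^k-Z_m\|_2^2\le C|k|/q_m$ for $|k|\le q_m$;
\item[(c)] $\|Z_m-\phi(q_m\,\cdot)\|_2^2\le Cq_m/q_{m+1}$;
\item[(d)] if $K\geq 1$ and $\{j\alpha:0\le j<N\}$ is $K/N$-dense, then $\Leb\{S_N\phi\in J\}\le CK\sqrt{|J|}$ for every interval $J$.
\end{enumerate}
\end{lemma}
\begin{proof}
Conjugation is a contraction of $L^2$ which commutes with translations and with the maps $x\mapsto qx$, $q\geq1$. By the Denjoy--Koksma inequality, $|S_{q_m}\psi|\le2$. So (a) follows from Zygmund's theorem that $\int e^{|\tilde F|}$ is bounded by an absolute constant for real $F$ with $|F|\le1$ \cite[Chapter VII]{Zy}. It also suffices to prove (b) and (c) with $\psi$ in place of $\phi$.

Let $0<k\le q_m$ and $0\le y\le|\delta_{m-1}|$. Then $S_k\psi(x+y)-S_k\psi(x)=ky-\mathbf 1_E(x)$, where $E$ is a union of $k$ disjoint arcs of length $y$. The squared norm of this function is at most $ky$. The case $k=q_m$ gives the first part of (b). The second part follows from the identity
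\[
S_{q_m}\psi(x+k\alpha)-S_{q_m}\psi(x)=S_k\psi(x+\delta_m)-S_k\psi(x).
\]

Since $\psi(q_mx)=\sum_{j<q_m}\psi(x+jp_m/q_m)$, the function $S_{q_m}\psi-\psi(q_m\,\cdot)$ has $L^1$ norm at most $2q_m|\delta_m|$. It is bounded by $3$, and (c) follows.

For (d) we may assume that $|J|\le1$. Consider one of the $N$ intervals of continuity of $S_N\phi$. If $C_f>0$, then $\phi''(x)\ge C_f\|x\|^{-2}$, so $S_N\phi''\ge C_fN^2/K^2$. The preimage of $J$ in this interval therefore has measure $O(K\sqrt{|J|}/N)$. If $C_f=0$, the slope is $\kappa N$ and the preimage has measure $O(|J|/N)$.
\end{proof}

By (a) the sequence $(q_m,q_m)$ is tight. By (a) and (d), every limit law of its lag is non-atomic and has exponential decay. In particular the flow is weakly mixing.

\subsection{Spectral disjointness}
For rotations of bounded type we use a description of all weak limits, which is proved in the next subsection.

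\begin{lemma}\label{lem:dich}
Let $\alpha$ have bounded partial quotients. There is $C_0$ such that every sequence $t_n\to\infty$ has a subsequence along which $U_{t_n}\to\Psi$ and one of the following holds:
\begin{enumerate}
\item[(A)] $\Psi=0$ almost everywhere with respect to $\sigma^c$;
\item[(B)] $\Psi=\hat P$, where $P$ is a probability measure with exponential decay, and $P(J)\le C_0\sqrt{|J|}$ for every interval $J$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:rot}]
\textbf{Unbounded partial quotients.} Choose indices $m$ along which $q_m/q_{m+1}\to0$, the sign $\pm$ of $\delta_m$ is constant, and $Z_{m+1}$ converges in law. Apply Corollary \ref{cor:crit} to the tight sequences $(q_m,q_m)$ and $(q_{m+1},q_{m+1})$, with $v(x)=\pm q_mx$ and $Y(v)=-\phi(\pm v)$. Condition \eqref{eq:c1} follows from Lemma \ref{lem:rotest}(c). Condition \eqref{eq:c2} holds because $v(x+N\alpha)-v(x)=N|\delta_m|$ and $q_{m+1}|\delta_m|\to1$. We are in case (a), so the flow has separated rescalings.

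\textbf{Bounded partial quotients.} Suppose that $(\rho,s,c)$ is an obstruction. Let $t_n\to\infty$ satisfy $U_{t_n}\to\hat P$, where $P$ is non-atomic and has exponential decay. A subsequence of $(q_m)$ is an example. Apply Lemma \ref{lem:dich} to $st_n$. By Lemma \ref{lem:obs}, the limit equals $\zeta\hat P(s\theta+c)$ for $\rho$-a.e.\ $\theta$. This excludes (A), so the limit is $\hat P_1$ with $P_1$ as in (B).

By analyticity, $\hat P_1(\theta)=\zeta\hat P(s\theta+c)$ for all $\theta$. At $\theta=0$ we get $|\hat P(c)|=1$, so $c=0$ and $\zeta=1$. Thus $P_1$ is the image of $P$ under $r\mapsto sr$. We can repeat the argument, starting from $P_1$. By induction, the image of $P$ under $r\mapsto s^kr$ satisfies the bound in (B) for every $k\geq1$. This is impossible, since these images converge to a Dirac mass.
\end{proof}

\subsection{Proof of Lemma \ref{lem:dich}}
Let $\mathfrak a_m\le A$ for all $m$, and put $\eta=1/(A+3)$. For a positive integer $N$, let
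\[
B(N)=\{m\ge0:\|Nq_m\alpha\|>\eta\}.
\]
This set is finite. We first show that
\begin{equation}\label{eq:digits}
N=\sum_{m\geq0}\pm d_mq_m,\qquad d_m\in\Z,\qquad\sum_m|d_m|\le3(A+1)\,\#B(N).
\end{equation}
Let $e_m\in[-\frac12,\frac12)$ be congruent to $Nq_m\alpha$ modulo one, and put $d_m=e_{m+1}-\mathfrak a_{m+1}e_m-e_{m-1}$. This is an integer with $|d_m|\le A+1$. It vanishes unless one of $m-1,m,m+1$ lies in $B(N)$. The numbers $w_m=q_me_{m-1}-q_{m-1}e_m$ satisfy $w_0=0$ and $w_{m+1}=-w_m-d_mq_m$. For large $m$ we have $e_m=N\delta_m$, and so $w_m=\pm N$. This proves \eqref{eq:digits}.

Put $N_n=\lfloor t_n\rfloor$ and $k_n=\#B(N_n)$. After passing to a subsequence, $k_n$ is bounded or tends to infinity.

\smallskip
\textbf{The case of bounded $k_n$.} Passing to a further subsequence and discarding the terms of \eqref{eq:digits} with bounded index, we get $t_n=N_n'+O(1)$. Here $N_n'$ is a sum of a fixed number of terms $\pm q_m$ whose indices tend to infinity. Hence $\|N'_n\alpha\|\to0$ and
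\[
t_n-S_{N_n'}f=(t_n-N_n')-S_{N_n'}\phi+o(1).
\]
The function $S_{N'_n}\phi$ is a sum of a fixed number of translates of functions $\pm Z_m$. By Lemma \ref{lem:rotest}(a) and H\"older's inequality, $(N'_n,t_n)$ is tight, and every limit law of its lag has exponential decay. Since $\alpha$ is of bounded type, Lemma \ref{lem:rotest}(d) applies to every $N$, with $K$ depending only on $A$. Proposition \ref{prop:crit}(i) now gives (B).

\smallskip
\textbf{The case $k_n\to\infty$.} By \eqref{eq:digits} and Lemma \ref{lem:rotest}(a), $\|S_{N_n}f-N_n\|_1=O(k_n)$. Since $\inf f>0$, it follows that
\begin{equation}\label{eq:spread}
\mu^f\{z:|N(z,t_n)-N_n|\le k_n^2\}\to1 .
\end{equation}
For each $n$ choose elements $m_1<m_2<\cdots$ of $B(N_n)$ with $m_1\ge k_n/3$, in such a way that their number and their smallest gap both tend to infinity with $n$. Put
\[
V_{j,n}(x)=Z_{m_j}(x)-Z_{m_j}(x+N_n\alpha).
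\]
By a diagonal argument we may assume that $U_{t_n}\to\Psi$, and that $(V_{1,n},\dots,V_{K,n})$ converges in law to $(V_1,\dots,V_K)$ for every $K$.

Fix $K$. For $J\subset\{1,\dots,K\}$ let $q^J=\sum_{j\in J}q_{m_j}$. Split $S_{q^J}f$ into blocks of lengths $q_{m_j}$, in increasing order. Lemma \ref{lem:rotest}(b) shows that $(q^J,q^J)$ is tight, with lag $-\sum_{j\in J}Z_{m_j}+o(1)$. The denominators grow exponentially, so the same lemma gives
\[
\sum_{|k|\le k_n^2}\|Z_{m_j}\circ T^k-Z_{m_j}\|_2^2=O(k_n^4/q_{m_j})\to0 .
\]
Together with \eqref{eq:spread}, this yields $Z_{m_j}-Z_{m_j}\circ T^f_{t_n}=V_{j,n}+o(1)$. Proposition \ref{prop:crit}(ii), applied to these $2^K$ tight sequences, gives
\begin{equation}\label{eq:cos}
|\Psi(\theta)|^2\le\E\prod_{j=1}^K\cos^2(\theta V_j/2)\qquad\text{for $\sigma$-a.e. }\theta.
\end{equation}

\emph{The variables $V_j$ are independent.} Let $\chi_j$ be bounded Lipschitz functions. Put $F=\prod_{j<K}\chi_j(V_{j,n})$ and $G=\chi_K(V_{K,n})$. Let $l=\lfloor(m_{K-1}+m_K)/2\rfloor$. By Lemma \ref{lem:rotest}(b),
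\[
\sup_{|y|\le1/q_l}\|F(\cdot+y)-F\|_1\to0,\qquad\max_{0\le k<q_l}\|G\circ T^k-G\|_1\to0 .
\]
The first relation implies that $q_l^{-1}S_{q_l}F-\int F\to0$ in $L^1$. The second implies that $\int FG-\int q_l^{-1}(S_{q_l}F)\,G\to0$. Hence $\int FG-\int F\int G\to0$, and independence follows by induction on $K$.

\emph{The variables $V_j$ are not small.} For $m=m_j$, the Fourier coefficient of $V_{j,n}$ at $q_m$ has modulus
\[
\frac{|\hat\phi(1)|}{q_m}\,\Bigl|\frac{\sin\pi q_m\delta_m}{\sin\pi\delta_m}\Bigr|\,\bigl|1-e^{2\pi iN_nq_m\alpha}\bigr| .
\]
This is bounded below, because $m\in B(N_n)$ and $q_m|\delta_m|<q_m/q_{m+1}\le\frac{A+1}{A+2}$. The $L^2$ norms of $V_{j,n}$ are bounded. So $\E|V_j|\ge c_0>0$ and $\E V_j^2\le C$, uniformly in $j$. Therefore a subsequence of $(V_j)$ converges in law to some $V$ which is not almost surely zero.

For all but countably many $\theta$ we have $\E\cos^2(\theta V/2)<1$. For such $\theta$, independence shows that the right side of \eqref{eq:cos} tends to zero as $K\to\infty$. This gives (A). \qed

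\section{Flows over IETs and logarithmic singularities}\label{sec:iet}

In this section we prove Theorem \ref{thm:iet}. Constants may depend on $T$ and $f$, but not on the index $k$ introduced below.

\subsection{The choice of induction times}
\begin{lemma}\label{lem:times}
For almost every $\la$ there are $C>0$, $\eta\in(0,1)$ and levels $i_k\to\infty$, $k\geq3$, such that for $i=i_k$:
\begin{enumerate}
\item[(a)] the numbers $\la^i_a/|I^i|$ differ by less than $k^{-4}$ from $1-\frac1k$ for $a=\sA$, from $\frac1k$ for $a=\sB$, and from $0$ for the middle letters;
\item[(b)] for every orbit segment $\cO$ of length $N\le Q_i$ and every interval $J\subset[0,1)$,
\[
\bigl|\#(\cO\cap J)-N|J|\bigr|\le C(1+Q_i|J|)^{1-\eta}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
By (F3) there is a positive integer $R$ with $\log Q_i-Ri\to-\infty$. This sequence attains a new minimum infinitely often. At such $i$,
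\begin{equation}\label{eq:hyp}
Q_i\le e^{Rr}Q_{i-r}\qquad(0\le r<i).
\end{equation}
Condition \eqref{eq:hyp} defines an element of $\mathcal F_i$. Lemma \ref{lem:future}, applied for all $R$ and $k$, gives arbitrarily large levels $i_k$ satisfying both \eqref{eq:hyp} and (a). We show that \eqref{eq:hyp} implies (b) when $i$ is large.

Let $1\le j<l\le i$. The interval $J$ is a union of floors of level $j$ and of at most two parts of such floors. By (F1) and (F2), a full passage $\cO'$ through a tower of level $l$ satisfies
\[
\bigl|\#(\cO'\cap J)-\#\cO'\,|J|\bigr|\le C\,\#\cO'\,\bigl(\xi^{l-j}|J|+Q_j^{-1}\bigr).
\]
The segment $\cO$ consists of full passages and at most two partial ones. A partial passage contributes $O(Q_l(|J|+Q_j^{-1}))$ to the error. So the total error is
\[
O\bigl(\xi^{l-j}Q_i|J|+Q_l|J|+Q_i/Q_j\bigr).
\]
Put $y=Q_i|J|$ and $r=1+\lfloor\log(1+y)/(4R)\rfloor$, and take $l=i-r$, $j=i-2r$. For large $i$ we have $y\le e^{Ri}$, so $j\ge1$. By (F1) and \eqref{eq:hyp}, the error is $O(\xi^ry+2^{-r}y+(1+y)^{1/2})$. This gives (b).
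\end{proof}

\subsection{Decomposition into towers}
Fix such a $\la$, with $T$ ergodic. Let $k$ be large, and write $i=i_k$, $Q=Q_i$ and $\ell=|I^i|\asymp1/Q$. We use two Rokhlin towers of intervals. In each of them, the \emph{position} of a point is its relative coordinate in $[0,1]$ within its floor.

\emph{The short tower} has base $I^i_\sA$ and height $p_k=q^i_\sA\asymp Q$. Its measure is $1-O(1/k)$, and $T^{p_k}$ translates its base by $\ell(1/k+O(k^{-4}))$. Let $v_k$ be the position in this tower, extended by zero outside it.

\emph{The long tower} has base and height
\[
J_k=\ell\,[2k^{-3},\,k^{-1}-2k^{-3}],\qquad q_k=(k-1)q^i_\sA+q^i_\sB\asymp kQ .
\]
By Lemma \ref{lem:times}(a), for $0\le n<k$ the $n$-th image of $J_k$ under the induced map lies in $\ell\,[\frac nk+k^{-3},\frac{n+1}k-k^{-3}]$. These intervals are disjoint. The last one lies in $I^i_\sB$ and the others lie in $I^i_\sA$. So the long tower is indeed a tower, each of its floors lies in a floor of level $i$, and $T^{q_k}$ translates $J_k$ by $O(k^{-3}\ell)$. From $\sum_aq_a^i\la_a^i=1$ we get
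\begin{equation}\label{eq:meas}
q_k|J_k|=1+O(k^{-2}).
\end{equation}

Both towers have measure tending to one, and in both the translation is small compared with the length of the base. Hence $p_k$ and $q_k$ are rigidity sequences for $T$. The description of the images of $J_k$ also gives
\begin{equation}\label{eq:pos}
\|v_k(T^nx)-n/q_k\|=O(1/k)\qquad(x\in J_k,\ 0\le n<q_k).
\end{equation}
If moreover $T^{q_k}x\in J_k$, then \eqref{eq:pos} holds for $0\le n<2q_k$. This proves \eqref{eq:c2}.

We need one more count. Let $\cO$ be the orbit segment of length $q_k$ of a point of $J_k$. Then
\begin{equation}\label{eq:fine}
\#(\cO\cap J)=q_k|J|+O(1)\qquad\text{for intervals with }|J|\le1/Q.
\end{equation}
Indeed, $J$ meets only $O(1)$ floors of level $i$, by Lemma \ref{lem:times}(b) applied to their left endpoints. In each of these floors, the complement of the long tower has measure $O(k^{-2}\ell)$. Therefore $\#(\cO\cap J)\,|J_k|=|J|+O(k^{-2}\ell+|J_k|)$. Now divide by $|J_k|$, and use \eqref{eq:meas} and $q_k|J|\le k$.

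\subsection{Estimates on Birkhoff sums of derivatives}
\begin{lemma}\label{lem:der}
Let $x$ lie in the base of one of the two towers, at position $v\in(0,1)$, and let $\delta=\min(v,1-v)$.
\begin{enumerate}
\item[(a)] In the short tower, $|S_nf_0'(x)|\le CQ/\delta$ for $0\le n\le p_k$. If $C_f>0$, then also $S_{p_k}f_0''(x)\ge Q^2/C$.
\item[(b)] In the long tower, $|S_{q_k}f_0'(x)|\le Cq_k/\delta$, and $|S_nf_0'(x)|\le Ckq_k/\delta$ for $0\le n\le q_k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\cO$ be an orbit segment of length $N$ which stays at distance at least $r_0$ from all the points $l_a,r_a$. Suppose that $|\#(\cO\cap J)-N|J||\le\omega(|J|)$ for all intervals $J$. Put $n(r)=\#(\cO\cap[l_a,l_a+r))$. Then
\[
\sum_{y\in\cO\cap I_a}\frac1{y-l_a}=\frac{n(\la_a)}{\la_a}+\int_{r_0}^{\la_a}\frac{n(r)}{r^2}\,dr
=N\log\frac1{r_0}+O\Bigl(N+\int_{r_0}^1\frac{\omega(r)}{r^2}\,dr\Bigr).
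\]
The same formula holds at the right endpoints. Since $\sum_aC^+_a=\sum_aC_a^-$, the main terms cancel, and
\[
\sum_{y\in\cO}f_0'(y)=O\Bigl(N+\int_{r_0}^1\frac{\omega(r)}{r^2}\,dr\Bigr).
\]
For the segments in the lemma we may take $r_0$ to be $\delta$ times the length of the base.

In (a) take $\omega(r)=C(1+Qr)^{1-\eta}$. The integral is then $O(1/r_0+Q)=O(Q/\delta)$. A segment of length at most $q_k$ splits into at most $k$ segments of length at most $Q$. So for the partial sums in (b) we may take $k$ times this $\omega$. For the full sum in (b), \eqref{eq:fine} allows us to take instead $\omega(r)=C$ on $r\le1/Q$. The integral is then $O(1/r_0+kQ)=O(q_k/\delta)$.

Finally, let $C_a^+>0$. By Lemma \ref{lem:times}(b), for a large constant $C_1$ every orbit segment of length $p_k$ meets $[l_a,l_a+C_1/Q)$. Since $f_0''\ge0$ everywhere, $S_{p_k}f_0''(x)\ge C_a^+Q^2/C_1^2$.
\end{proof}

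\begin{lemma}\label{lem:profile}
Let $f$ be as in \eqref{eq:roof}, and let $\kappa=\int g'$. Consider either of the two sequences of towers, and write $N_k$ for the height and $u_k$ for the position. Along a subsequence there are constants $c_k$ such that
\[
S_{N_k}f-c_k=W(u_k)+\kappa u_k+o(1).
\]
Here $W$ is convex on $(0,1)$, $|W(v)|\le C\log\frac1{\min(v,1-v)}$, and $W=0$ if $C_f=0$. If $C_f>0$, then for the short towers $W$ is strictly convex.
\end{lemma}
\begin{proof}
Let $x(v)$ be the point of the base at position $v$. The functions
\[
W_k(v)=S_{N_k}f_0(x(v))-S_{N_k}f_0(x(\tfrac12))
\]
are convex. By Lemma \ref{lem:der}, $|W_k'(v)|\le C/\min(v,1-v)$. For the short towers and $C_f>0$ we also have $W_k''\ge1/C$. So a subsequence converges locally uniformly to a function $W$ with the stated properties.

Next, $S_{N_k}g(x(v))-S_{N_k}g(x(0))=\int_{E_k}g'$, where $E_k$ is the part of the tower with position less than $v$. We have $\Leb(E_k)\to v$ and $\Leb(E_k\triangle TE_k)\to0$. By ergodicity, $\mathbf 1_{E_k}\to v$ in the weak-$*$ topology, so the integral tends to $\kappa v$. This proves the required formula on the base.

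It remains to compare $T^nx$ with $x$, for $0\le n<N_k$. Fix $\delta>0$. Up to a proportion $2\delta+o(1)$ of the base, both $x$ and $x'=T^{N_k}x$ lie in the base at positions in $[\delta,1-\delta]$. We have
\begin{equation}\label{eq:floors}
S_{N_k}f(T^nx)-S_{N_k}f(x)=S_nf(x')-S_nf(x).
\end{equation}
The distance $|x'-x|$ is $O(1/(kQ))$ in the short tower and $O(1/(k^2q_k))$ in the long one. By Lemma \ref{lem:der}, the contribution of $f_0$ to \eqref{eq:floors} is $O(1/(k\delta))$ in both cases. The contribution of $g$ is at most the integral of $|g'|$ over a set of measure $N_k|x'-x|\to0$. Since $\delta$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Spectral disjointness}
\begin{proof}[Proof of Theorem \ref{thm:iet}]
(i) Apply Lemma \ref{lem:profile} to both sequences of towers, along a common subsequence. The short towers give a tight sequence $(p_k,b_k)$ satisfying \eqref{eq:c1}, where $Y(v)=-W(v)-\kappa v$ is strictly concave, or affine and non-constant. The law of $Y$ is non-atomic, so the flow is weakly mixing. The long towers give a tight sequence $(q_k,a_k)$. Its limit law has exponential decay, by the logarithmic bound on $W$. We have already checked \eqref{eq:c2}, so Corollary \ref{cor:crit}(a) applies.

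(ii) For $0<\ep<1$, let $E_{k,\ep}$ be the set of points $T^nx$, where $x\in J_k$ has position less than $\ep$ and $q_k/3\le n\le2q_k/3$. As in the previous proof, $\mathbf 1_{E_{k,\ep}}\to\ep/3$ weakly. So no set of positive measure is disjoint from $E_{k,\ep}$ for all large $k$. Hence for almost every $\beta$ there is a subsequence along which $\beta\in E_{k,\ep_k}$ with $\ep_k\to0$. Along it, $\beta$ lies in both towers, and its position in the long tower tends to $0$. By \eqref{eq:pos} we may also assume that $v_k(\beta)\to v_0\in[\frac13,\frac23]$.

On the base of either tower, $S_{N_k}f$ is constant apart from a jump of size $b$ at the position of $\beta$. If $x$ and $x'$ lie in the base, the difference \eqref{eq:floors} vanishes unless this position lies between them. So the long towers give a tight sequence whose limit law is a Dirac mass, and the short towers satisfy \eqref{eq:c1} with $Y=-b\mathbf 1_{[v_0,1)}$. Corollary \ref{cor:crit}(b) applies.
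\end{proof}

\section{Flows over IETs under piecewise constant roof function}\label{sec:const}

In this section the roof equals $h_a>0$ on $I_a$. The difference between the periods of two cylinders need no longer be bounded, and Corollary \ref{cor:crit} is replaced by the following statement.

\begin{proposition}\label{prop:veech}
Fix an irreducible $\pi$ and $h\in\R_{>0}^\cA$. For almost every $\la$ the following holds. If the special flow has an obstruction $(\rho,s,c)$, then $\pi$ has genus at least two, and
\begin{equation}\label{eq:veech}
\lim_{n\to\infty}\int|e^{i\theta h_a^n}-1|^2\,d\rho(\theta)=0\qquad\text{for all }a\in\cA.
\end{equation}
\end{proposition}

We first deduce Theorem \ref{thm:transl}, and then prove the proposition.

\subsection{Spectral disjointness}
The next lemma is a counting argument of Erd\H{o}s--Kahane type, as in \cite{BS}.

\begin{lemma}\label{lem:dim}
Assume (F3) and \eqref{eq:veech}, and let $I\subset\R$ be a compact interval. There are sets $E_n$, each a union of $e^{o(n)}$ intervals of length $2^{-n}$, such that $\rho(I\setminus E_n)\to0$.
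\end{lemma}
\begin{proof}
Let $N_i(\theta)\in\Z^\cA$ be obtained by rounding the coordinates of $\theta h^i/2\pi$. Then $|N_{i+1}-M_i^\top N_i|_\infty\le(\|M_i\|+1)/2$. So, given $N_i$, there are at most $(\|M_i\|+2)^d$ possibilities for $N_{i+1}$. Call $i$ \emph{irregular} for $\theta$ if $N_{i+1}\ne M_i^\top N_i$. This requires $|\theta h^i/2\pi-N_i|_\infty\ge1/(2\|M_i\|)$.

Let $R_n(\theta)$ be the sum of $\log(\|M_i\|+2)$ over the irregular $i<n$. We have $\int R_n\,d\rho=o(n)$. Indeed, for fixed $K$ the indices with $\|M_i\|\le K$ contribute $o(n)$ by \eqref{eq:veech}, and the remaining ones are controlled by (F3). So there are $\ep_n\to0$ with $\rho\{R_n>\ep_nn\}\to0$.

Let $\theta\in I$ satisfy $R_n(\theta)\le\ep_nn$. There are at most $\ep_nn$ irregular indices, so there are $e^{o(n)}$ choices for the set of these indices. For each such set there are $O(e^{d\ep_nn})$ choices for $N_n$. Finally, by (F1), $N_n$ determines $\theta$ up to $O(2^{-n})$.
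\end{proof}

We use two published H\"older estimates.
\begin{enumerate}
\item[(H1)] For almost every translation surface in a stratum of genus at least two there is $\ep_0>0$ such that, for every Lipschitz $F$, the spectral measure for the vertical flow satisfies $\sigma_F([\theta-r,\theta+r])=O(r^{\ep_0})$ as $r\to0$, uniformly for $\theta$ in compact subsets of $\R\setminus\{0\}$. See \cite[Theorem 1.1]{BS} and \cite{Fo}.
\item[(H2)] If $\pi$ has genus at least two, then for almost every $\la$ the same estimate holds for the spectral measures of Lipschitz functions under $T_{\pi,\la}$, on compact subsets of $(\R/2\pi\Z)\setminus\{0\}$. See \cite[Theorem 1.1]{AFS}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:transl}]
(i) In zippered rectangle coordinates $(\pi,\la,\tau)$, the Masur--Veech measure class is the Lebesgue class. The vertical flow is the special flow over $T_{\pi,\la}$ with a height vector $h$ that depends only on $\pi$ and $\tau$. The full measure condition in the proof of Proposition \ref{prop:veech} is Borel in $(\la,h)$. By Fubini's theorem, its conclusion holds for almost every surface, as do (F3), (H1) and weak mixing \cite{AF}.

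Suppose that such a surface has an obstruction $(\rho,s,c)$. Lipschitz functions are dense in $L^2$ and $\rho$ is non-atomic. So there are a Lipschitz $F$, a compact interval $I\not\ni0$, and a non-zero measure $\rho'$ on $I$ with $\rho'\le\rho$ and $\rho'\le\sigma_F$. By Lemma \ref{lem:dim} and (H1),
\[
\rho'(I)\le\rho(I\setminus E_n)+e^{o(n)}2^{-\ep_0n}\to0,
\]
which is a contradiction.

(ii) Take $h=(1,\dots,1)$, so that the time-one map of the flow is $T\times\mathrm{Id}$. We claim that for almost every $\la$ there is no obstruction. In genus one this is part of Proposition \ref{prop:veech}. In higher genus, the image of $\rho$ in $\R/2\pi\Z$ would be a non-atomic spectral measure of $T$. The covers of Lemma \ref{lem:dim} project to the circle, and (H2) gives a contradiction as in (i).

Almost every $T$ is weakly mixing \cite{AF}. The spectral type of $T^K$ on functions of zero mean is then the image of $\sigma^c$ under $\theta\mapsto K\theta\bmod2\pi$. If the images for $K$ and $L$ were not mutually singular, then $\sigma^c$ would not be singular to its image under $\theta\mapsto(K\theta+2\pi n)/L$ for some $n\in\Z$. This has just been excluded.
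\end{proof}

\subsection{The description of the construction}
A \emph{test function} of level $j$ is a function on $X^f$ of the form
\[
G(T^f_t(x,0))=\chi_a(t)\qquad(x\in I^j_a,\ 0\le t<h^j_a),
\]
where the $\chi_a$ are step functions with finitely many rational jump points and values in $\mathbb Q+i\mathbb Q$. The data $(j,(\chi_a))$ range over a countable set which does not depend on $\la$. For almost every $\la$ the test functions are dense in $L^2$.

Fix $G$ and a level $i\ge j$. For $x\in I_a^i$, the function $t\mapsto G(T^f_t(x,0))$ on $[0,h_a^i)$ does not depend on $x$. We call it the \emph{block} of the letter $a$. For a word $w=a_1\cdots a_r$ put $|w|=h^i_{a_1}+\dots+h^i_{a_r}$. Let $G_w$ be the $|w|$-periodic function on $\R$ which on $[0,|w|)$ is the concatenation of the blocks of $a_1,\dots,a_r$. Define
\[
e_w(t)=\Bigl(\frac1{|w|}\int_0^{|w|}|G_w(r+t)-G_w(r)|^2\,dr\Bigr)^{1/2}.
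\]
The function $e_w$ is even and subadditive, and $e_w(|w|)=0$. All these objects are determined by $h$ and the Rauzy path up to level $i$.

Let $x,y,z$ be letters which appear in this order in the top row of $\hat\pi$ and in the opposite order in the bottom row. For $m\in\{0,1\}$ we call the words
\[
u=x^{m+1}z,\qquad v=x^my
\]
\emph{adjacent}. Let $\Delta_i(G)$ be the maximum of $|e_u(|w|)-e_v(|w|)|$ over all adjacent pairs $(u,v)$ and all words $w$ with at most three letters.

\begin{lemma}\label{lem:adj}
For almost every $\la$ the following holds. If $(\rho,s,c)$ is an obstruction and $\sigma_F=\rho$, then for every test function $G$,
\[
\limsup_{i\to\infty}\Delta_i(G)\le C_s\|G-F\|,
\]
where $C_s$ depends only on $s$ and $\nu$.
\end{lemma}
\begin{proof}
\emph{The choice of a set of recurrence.} Fix an adjacent pair and put $W_k=u^kv^kx^mz$. Consider the exchange in which the length of each interval is the number of occurrences of its letter in $W_k$.
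\begin{itemize}
\item For $m=0$ the lengths of $x,y,z$ are $k,k,k+1$, and the translations are $2k+1$, $1$, $-2k$.
\item For $m=1$ the lengths are $3k+1,k,k+1$, and the translations are $2k+1$, $-2k$, $-4k-1$.
\end{itemize}
In both cases the cell $[n,n+1)$ is carried to $[n+1,n+2)$ with itinerary $u$ if $0\le n<k$, and with itinerary $v$ if $k\le n<2k$. The cell $[2k,2k+1)$ is carried to $[0,1)$ with itinerary $x^mz$. So all cells form one cycle, with itinerary $W_k$.

By continuity there is a non-empty open set $O_k\subset\Lambda$ with the following property. If $\la^i/|I^i|\in O_k$, there is an interval $J\subset I^i$ whose points begin with the itinerary $W_kW_k$ under the induced map. Moreover, the images of $J$ along the first copy of $W_k$ are disjoint and fill all but a proportion $1/k$ of $I^i$.

Apply Lemma \ref{lem:future} to the sets $O_k$ and the events $\{|e_u(|w|)-e_v(|w|)|>\eta\}\in\mathcal F_i$, for all $G,u,v,w,k$ and all rational $\eta>0$. This removes countably many null sets. Take any remaining $\la$, and suppose that one of these events occurs for infinitely many $i$. Then it occurs along levels $i_k\to\infty$ with $\la^{i_k}/|I^{i_k}|\in O_k$. It suffices to show that $\eta\le C_s\|G-F\|$.

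\emph{The rigidity time.} Let $a_k=|W_k|$, computed at level $i_k$. The points $T^f_r(x_0,0)$ with $x_0\in J$ and $0\le r<a_k$ are distinct, and they fill a set of measure at least $1-\nu/k$. For $0\le r<2a_k$ we have $G(T^f_r(x_0,0))=G_{W_k}(r)$. Hence for $0\le t\le a_k$ and $|\zeta|=1$,
\begin{equation}\label{eq:word}
\|U_tG-\zeta G\|^2=\frac1{a_k}\int_0^{a_k}|G_{W_k}(r+t)-\zeta G_{W_k}(r)|^2\,dr+O(\|G\|_\infty^2/k).
\end{equation}
This holds for every test function once $k$ is large. Taking $t=a_k$ and $\zeta=1$, we get $U_{a_k}\to1$. By Lemma \ref{lem:obs}, along a subsequence there is $\zeta$ with $|\zeta|=1$ and $\|U_{sa_k}F-\zeta F\|\to0$. Therefore
\begin{equation}\label{eq:approx}
\limsup_k\|U_{sa_k}G-\zeta G\|\le2\|G-F\|.
\end{equation}

\emph{Comparison of the two cylinders.} The stretches $u^k$ and $v^k$ occupy consecutive intervals of $[0,a_k)$. Each has relative length bounded below in terms of $\nu$, and together they have relative length $1-O(1/k)$. Since $0<s<1$, for large $k$ there is an interval $L_k$ inside the first stretch such that $L_k+sa_k$ lies inside the second, and $|L_k|\ge c_sa_k$. Here $c_s>0$ depends only on $s$ and $\nu$. On $L_k$ we have $G_{W_k}(r)=G_u(r)$ and $G_{W_k}(r+sa_k)=G_v(r+r_k)$ for some $r_k$. By \eqref{eq:word} and \eqref{eq:approx}, the quadratic mean of $G_v(\cdot+r_k)-\zeta G_u$ over $L_k$ is at most $2c_s^{-1/2}\|G-F\|+o(1)$.

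The numbers $|u|,|v|,|w|$ are $O(|L_k|/k)$. So $e_u(|w|)$ and $e_v(|w|)$ can be computed, up to $o(1)$, as quadratic means over $L_k\cap(L_k-|w|)$ and over its translate by $r_k$, respectively. The triangle inequality gives $\eta\le4c_s^{-1/2}\|G-F\|$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:veech}}
Let $\la$ and $F$ be as in Lemma \ref{lem:adj}. Let $G$ be a test function, and write $\Delta=\Delta_i(G)$ and $H=\max_ah_a^i$. For every middle letter $y$, the triple $(\sA,y,\sB)$ gives the adjacent pairs
\begin{equation}\label{eq:pairs}
(\sA\sB,\,y),\qquad(\sA\sA\sB,\,\sA y).
\end{equation}
Let $\mathbf e_a$ be the standard basis of $\R^\cA$. The vectors $\mathbf e_\sA+\mathbf e_\sB-\mathbf e_y$ are orthogonal to $\mathbf e_\sA$ and $\mathbf e_\sB$ for the form $\Omega_{\hat\pi}$, and they have the same mutual pairings as the vectors $\mathbf e_y$. Hence the genus is at least two if and only if two middle letters appear in opposite orders in the two rows.

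\smallskip
\textbf{Genus at least two.} Let $y_1,y_2$ be two such letters, with $y_1$ first in the top row. The triple $(\sA,y_1,y_2)$ gives the adjacent pair $(\sA y_2,y_1)$. Together with \eqref{eq:pairs}, it joins any two words of the family
\[
\mathcal W=\{\sA\sB,\ \sA\sA\sB\}\cup\{y,\ \sA y:\ y\text{ middle}\}
\]
by a chain of at most five adjacent pairs. Since $e_{w'}(|w'|)=0$, we get $e_w(|w'|)\le5\Delta$ for all $w,w'\in\mathcal W$. Now $h^i_\sA=|\sA\sA\sB|-|\sA\sB|$, and $h^i_a=|\sA a|-h^i_\sA$ for $a\ne\sA$. By subadditivity,
\begin{equation}\label{eq:periods}
e_w(h_a^i)\le15\Delta\qquad(w\in\mathcal W,\ a\in\cA).
\end{equation}

For functions on an interval of length $O(H)$, write $G_1\approx G_2$ if $\int|G_1-G_2|^2=O(\Delta^2H)$. The constants here depend only on $\nu$. Let $a\ne\sA$. The function $G_{\sA a}$ equals $G_\sA$ on $[0,h^i_\sA)$, and $G_{\sA a}(\cdot+h^i_\sA)\approx G_{\sA a}$ by \eqref{eq:periods}. Using this a bounded number of times, we get $G_{\sA a}\approx G_\sA$ on $[0,5H]$. It follows that
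\begin{align*}
(\text{block of }a)=G_{\sA a}(\cdot+h^i_\sA)&\approx G_\sA(\cdot+h^i_\sA)=G_\sA&&\text{on }[0,h_a^i),\\
G_\sA(\cdot+h_a^i)\approx G_{\sA a}(\cdot+h^i_a)&\approx G_{\sA a}\approx G_\sA&&\text{on }[0,4H].
\end{align*}
For $a=\sA$ the two conclusions are exact. Thus every block is approximately an initial piece of $G_\sA$, and every $h_a^i$ is approximately a period of $G_\sA$.

At most $2\nu+1$ consecutive blocks are needed to cover $[0,2H]$. Hence \emph{every} concatenation of blocks is $\approx G_\sA$ on $[0,2H]$. In particular, for all $x\in I^i$ and $a\in\cA$,
\[
\int_0^H\bigl|G(T^f_{r+h^i_a}(x,0))-G(T^f_r(x,0))\bigr|^2dr=O(\Delta^2H).
\]
Integrating over $x\in I^i$ and using (F1), we obtain $\|U_{h^i_a}G-G\|=O(\Delta_i(G))$. By Lemma \ref{lem:adj}, $\limsup_i\|U_{h^i_a}F-F\|\le C\|G-F\|$, with $C$ independent of $G$. The test functions are dense, so \eqref{eq:veech} follows.

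\smallskip
\textbf{Genus one.} For a middle letter $y$ put $\tau^i_y=h^i_\sA+h^i_\sB-h^i_y$. In this case $\mathbf e_\sA+\mathbf e_\sB-\mathbf e_y\in\ker\Omega_{\hat\pi}$. The Rauzy--Veech matrices induce only finitely many maps $\ker\Omega_{\hat\pi}\to\ker\Omega_\pi$, because they match the spanning vectors attached to the singularities \cite[Section 5]{Ve84}. So $\tau^i_y$ takes finitely many values as $i$ varies.

By \eqref{eq:pairs} and subadditivity, $e_w(\tau_y^i)\le3\Delta$ when $w$ is $\sA\sB$ or a middle letter. Every letter occurs in one of these words. Since $\tau_y^i$ is bounded and the blocks become long, it follows that
\[
\|U_{\tau_y^i}G-G\|=O(\Delta_i(G))+o(1).
\]
As before, $\|U_{\tau^i_y}F-F\|\to0$. The measure $\sigma_F$ is non-atomic, so $U_\tau F\neq F$ for $\tau\ne0$. Hence for large $i$ we have $h_y^i=h^i_\sA+h^i_\sB$ for all middle letters $y$.

For such $i$, the middle intervals move as one interval, of some length $l\ge0$. The IET of level $i$ is induced from the exchange of two intervals of lengths $\la^i_\sA+l$ and $l+\la^i_\sB$. The points of the middle interval return after one visit to each of these two intervals, and the other points return at once. Our flow is therefore isomorphic to the special flow over this exchange with heights $h^i_\sA$ and $h^i_\sB$. That is a linear flow on a torus, and it has discrete spectrum. This contradicts the existence of $\rho$. \qed

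\end{document}
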